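\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[left=2.65cm,right=2.65cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\psl}{(-\Delta)^s_p}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\W}{W^{s,p}_0(\Omega)}

\title[Accumulation of eigenvalues for $\psl$]{Iterated accumulation of eigenvalues of the fractional $p$-Laplacian in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Dirichlet spectrum of the fractional $p$-Laplacian in a ball of $\R^N$ is not discrete, for all $0<s<1$, $1<p<2$, and $N\ge 3$. More precisely, its derived set of order $\lfloor (N-1)/2\rfloor$ is unbounded. The proof rests on a weak Harnack inequality for reflections and on the instability of eigenfunctions which vanish to high order.
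\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec1}

\noindent
This paper is concerned with the critical values of the Rayleigh quotient
\[
R(u)=\Big(\int_\Omega|u|^p\,dx\Big)^{-1}\int_{\R^N\times\R^N}\frac{|u(x)-u(y)|^p}{|x-y|^{N+ps}}\,dx\,dy
\]
among the functions $u\in W^{s,p}(\R^N)\setminus\{0\}$ vanishing outside a bounded Lipschitz domain $\Omega\subset\R^N$, where $0<s<1<p$. These are the numbers $\lambda$ for which the problem
\begin{equation}\label{evp}
\begin{cases}
\psl u=\lambda|u|^{p-2}u & \text{in $\Omega$}\\
u=0 & \text{in $\Omega^c$}
\end{cases}
\end{equation}
has a non-trivial weak solution, the fractional $p$-Laplacian being
\[
\psl u(x)=2\,{\rm P.V.}\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{N+ps}}\,dy.
\]
We call them eigenvalues, and we denote their set by $\sigma(\Omega)$. For $p=2$, this set is a sequence tending to infinity.
\vskip2pt
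\noindent
For $p\neq2$, problem \eqref{evp} was introduced in \cite{LL}. The set $\sigma(\Omega)$ is closed, its minimum is simple and isolated \cite{LL,FP,BP}, and it contains a divergent sequence of min-max values, which obey Weyl-type bounds \cite{IS}. Little is known about the rest of it. The structure of the higher spectrum, starting with its countability, is singled out in \cite{LL} as probably the hardest question on the subject, and is again recorded as open in \cite[Remark 2.9]{BP}. We know of no published result telling whether the spectrum of a ball is discrete, or whether it is exhausted by the min-max values.
\vskip2pt
\noindent
More is available for the local $p$-Laplacian. Eigenvalues missed by the min-max procedure were found in \cite{BR} in the presence of a potential or a weight. For the pure Dirichlet problem they were found only recently, first in \cite{B} and then, for every $p\ne 2$, in \cite{P2}. The preprints \cite{P1,P2} point to discreteness as the main remaining problem. A non-discrete spectrum is constructed in \cite{BF}, but for a non-homogeneous equation on a disconnected set.
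\vskip2pt
\noindent
We prove that in the singular case discreteness fails on the simplest domain, and that it fails more and more severely as the dimension grows. Set $\sigma^{(0)}(\Omega)=\sigma(\Omega)$, and let $\sigma^{(j+1)}(\Omega)\subset\R$ be the set of accumulation points of $\sigma^{(j)}(\Omega)$. Given an integer $m$ with $2\le 2m<N$, we write the points of $\R^N$ as
\[
x=(z_1,\dots,z_m,x')\in\mathbb C^m\times\R^{N-2m}.
\]
Our result reads as follows:

\begin{theorem}\label{main}
Let $0<s<1$, $1<p<2$, and $2\le 2m<N$. Let $\Omega\subset\R^N$ be a bounded Lipschitz domain which contains the origin and is invariant under the rotations of each of the variables $z_1,\dots,z_m$. Then $\sigma^{(m)}(\Omega)$ is unbounded. In particular, if $B$ is a ball and $N\ge3$, then $\sigma(B)$ is not discrete, and its derived set of order $\lfloor(N-1)/2\rfloor$ is unbounded.
\end{theorem}

\noindent
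Thus, for large $\Lambda$, a ball has infinitely many eigenvalues below $\Lambda$. Only finitely many of them can belong to a divergent min-max sequence, whatever index is used to define it, and no Weyl law holds for the full spectrum. If $N\ge5$, the accumulation points themselves accumulate.
\vskip2pt
\noindent
The accumulation points we find are explicit: they are the minima of $R$ in classes of functions which oscillate rapidly around an axis. Such symmetry classes have been used for the local operator in \cite{ADS,BD}. We need no regularity of the eigenfunctions beyond boundedness. The proof has two parts:
\begin{itemize}[leftmargin=0.7cm]
\item[{\bf (a)}] Estimates for symmetric eigenfunctions: a weighted energy estimate shows that a minimizer $u$ vanishes to high order on the axis, while a weak Harnack inequality for the difference between $u$ and its reflections shows that $u$ is nowhere too flat;
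\item[{\bf (b)}] Instability: since $p<2$, adding a small bump of height $t$ on the axis increases $\int|u|^p$, beyond first order, by much more than $t^2$. By {\bf (a)}, the corresponding increase of the non-local energy is negligible in comparison. So $u$ is unstable in arbitrarily many directions, and this forces eigenvalues to accumulate at $R(u)$ from below.
\end{itemize}
The weak Harnack inequality in {\bf (a)} uses the device, found in \cite{S} and, for $\psl$, in \cite{IMS}, of treating the mass of a non-negative function at other points as a source term. We combine it with the usual splitting of the operator under a reflection \cite{JW,CL}. The weighted estimate follows Agmon's method \cite{A}, and the min-max step in {\bf (b)} is a version of Clark's argument \cite{C}. Our method gives no information for $p>2$ or $N\le2$, and it does not decide whether $\sigma(B)$ is countable.

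\section{Preliminary results and notation}\label{sec2}

\noindent
From now on $s,p,m,\Omega$ are as in Theorem \ref{main}. We set
\[
K(x,y)=|x-y|^{-N-ps},\qquad J(t)=|t|^{p-2}t,\qquad \delta v(x,y)=v(x)-v(y),\qquad [v]^p=\iint|\delta v|^pK,
\]
where integrals with no specified domain are taken over the whole space. The space $\W$ consists of the $v\in W^{s,p}(\R^N)$ vanishing a.e. in $\Omega^c$, and is compactly embedded in $L^p(\Omega)$. An eigenfunction is a function $u\in\W\setminus\{0\}$ such that
\begin{equation}\label{weak}
\iint J(\delta u)\,\delta v\,K=\lambda\int J(u)v\qquad\text{for all $v\in\W$.}
\end{equation}
Eigenfunctions are bounded \cite[Theorem 3.2]{FP}. For $v\in\W$ we have
\begin{equation}\label{split}
[v]^p=\iint_{\Omega\times\Omega}|\delta v|^pK+\int_\Omega\kappa|v|^p,\qquad \kappa(x)=2\int_{\Omega^c}K(x,y)\,dy.
\end{equation}
We will use the shifted functions (see \cite{DE})
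\[
\omega_a(t)=\int_0^{|t|}(|a|+\tau)^{p-2}\tau\,d\tau,\qquad a,t\in\R.
\]
They are even and convex in $t$, and they satisfy the elementary inequalities
\begin{gather}
\omega_a(t)\simeq(|a|+|t|)^{p-2}t^2\simeq\big(J(a+t)-J(a)\big)t\simeq|a+t|^p-|a|^p-pJ(a)t,\label{om1}\\
\omega_a(t+t')+|J(a+t)-J(a)|\,|t'|\le C\big(\omega_a(t)+\omega_a(t')\big),\qquad |J(a+t)-J(a)|\le C|t|^{p-1},\label{om2}
\end{gather}
with constants depending only on $p$. Up to Lemma \ref{circle} included, $c,C>0$ depend only on $N,s,p$.
\vskip2pt
\noindent
We write $z_i=\rho_ie^{{\rm i}\theta_i}$. We denote by $P_i$ the average with respect to $\theta_i$, and by $S_i$ the reflection $\theta_i\mapsto-\theta_i$. When $i$ is fixed we drop it, and we use $(\rho,\theta)$ for $x$ and $(\rho',\theta')$ for $y$. Replacing $z_i$ with $\rho$ turns $x$ into a point $\hat x$ of a half-space of $\R^{N-1}$, which labels the circle through $x$. With $\alpha=(N+ps)/2$, we have
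\[
K(x,y)=(2\rho\rho')^{-\alpha}\big(\cosh\ell-\cos(\theta-\theta')\big)^{-\alpha},\qquad \cosh\ell=1+\frac{|\hat x-\hat y|^2}{2\rho\rho'}.
\]
So $\ell$ is the distance between $\hat x$ and $\hat y$ in the hyperbolic metric $|d\hat x|/\rho$. For $k\in\N$, let $K_k(x,y)$ be the mean of $K(x,\cdot)$ over the $k$ points obtained by rotating $y$ by multiples of $2\pi/k$. When the rest of the integrand is $2\pi/k$-periodic in $\theta'$, we may replace $K$ with $K_k$. We can write
\[
K_k(x,y)=\overline K(\hat x,\hat y)\,h\big(k(\theta-\theta')\big),
\]
where $h=h_{k,\ell}$ is an even function with mean $1$ on $\T=\R/2\pi\mathbb Z$.

\begin{lemma}\label{ker}
{\rm (Periodized kernel)} Let $\mu=\min\{1,k\ell\}$.
\begin{itemize}[leftmargin=0.7cm]
\item[$(i)$] $h\ge c/\mu$ on $[-4\pi\mu,4\pi\mu]$. If $k\ell\ge1$, then $|h-1|\le Ce^{-k\ell/2}$.
\item[$(ii)$] There is $c_k>0$ such that, whenever $\sin k\theta>0$ and $\sin k\theta'>0$,
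\[
K_k(x,y)-K_k(x,Sy)\ge c_k\frac{(\rho\rho')^k\sin k\theta\,\sin k\theta'}{(|\hat x-\hat y|+\rho+\rho')^{N+ps+2k}}.
\]
In particular, $h$ is non-increasing on $[0,\pi]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g(\theta)=(\cosh\ell-\cos\theta)^{-\alpha}$, let $\bar g$ be its mean, and set $\ell_1=\min\{1,\ell\}$. Then
\[
h(\psi)=\frac1{k\bar g}\sum_{q=0}^{k-1}g\Big(\frac{\psi+2\pi q}k\Big),\qquad \frac{g(\theta)}{g(0)}=\Big(1+\frac{\sin^2(\theta/2)}{\sinh^2(\ell/2)}\Big)^{-\alpha}.
\]
Hence $\bar g\le C\ell_1g(0)$, and $g\ge cg(0)$ on $[-4\pi\ell_1,4\pi\ell_1]$. If $k\ell\le1$, the term $q=0$ gives the lower bound in $(i)$. If $k\ell\ge1$, at least $k\ell_1$ terms of the sum exceed $cg(0)$, and it follows again. For $|\tau|\le\ell/2$ we have
\[
{\rm Re}\big(\cosh\ell-\cos(\theta+{\rm i}\tau)\big)\ge\tfrac12(\cosh\ell-\cos\theta).
\]
Shifting the contour, we see that the Fourier coefficients of $g$ satisfy $|\hat g(q)|\le2^\alpha e^{-|q|\ell/2}\bar g$. Since $\hat h(q)=\hat g(kq)/\bar g$, this completes $(i)$.

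For $(ii)$, we write $K=c\int_0^\infty\tau^{\alpha-1}e^{-\tau|x-y|^2}d\tau$. Expanding in modified Bessel functions, we get
\[
K_k(x,y)-K_k(x,Sy)=4c\int_0^\infty\tau^{\alpha-1}e^{-\tau(|\hat x-\hat y|^2+2\rho\rho')}\sum_{j\ge1}I_{jk}(2\tau\rho\rho')\sin jk\theta\,\sin jk\theta'\,d\tau.
\]
By the method of images, the integrand is a positive multiple of the Dirichlet heat kernel of a plane sector of opening $\pi/k$, so it is non-negative. As $|\sin j\psi|\le j|\sin\psi|$, the first term of the series dominates when $\tau\rho\rho'$ is small in terms of $k$. Restricting to $\tau\le c_k'(|\hat x-\hat y|+\rho+\rho')^{-2}$ gives the inequality. It implies $h(\psi-\psi')\ge h(\psi+\psi')$ for $\psi,\psi'\in(0,\pi)$, whence the monotonicity.
\end{proof}

\noindent
Now we introduce the symmetry classes. Let $\bk=(k_1,\dots,k_m)\in(\N\cup\{\infty\})^m$ have at least one finite entry. We denote by $Y_\bk$ the space of all $v\in\W$ which depend on each $\theta_i$ only through $\sin k_i\theta_i$, and do not depend on $\theta_i$ if $k_i=\infty$. On $Y_\bk$ we have the linear involution $\iota v=-v\circ S_1\circ\dots\circ S_m$, and we set
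\[
X_\bk=\{v\in Y_\bk:\ \iota v=v\},\qquad \lambda_\bk=\min_{X_\bk\setminus\{0\}}R.
\]
Both $Y_\bk$ and $X_\bk$ are the fixed spaces of compact groups of linear maps preserving $[\,\cdot\,]$ and $\|\cdot\|_p$. Averaging the test function in \eqref{weak}, we see that critical points of $R$ in either space are eigenfunctions. In particular, $\lambda_\bk\in\sigma(\Omega)$.

\begin{lemma}\label{sym}
{\rm (Symmetric minimizers)}
\begin{itemize}[leftmargin=0.9cm]
\item[$(i)$] $\lambda_\bk\to\infty$ as $\min_ik_i\to\infty$.
\item[$(ii)$] If $k_j=\infty$, and $\bk(l)$ is obtained by replacing $k_j$ with $l\in\N$, then $\lambda_{\bk(l)}\to\lambda_\bk$ as $l\to\infty$.
\item[$(iii)$] $\lambda_\bk$ is attained at a function which is non-decreasing in $\sin k_i\theta_i$ for each finite $k_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a sequence of minimizers with unit $L^p$-norm and bounded energy. Up to a subsequence it converges in $L^p$, and the limit does not depend on $\theta_i$ if $k_i\to\infty$. In case $(i)$ the limit would be independent of all the angles and fixed by $\iota$, hence zero, which is absurd. In case $(ii)$ the inclusion $X_\bk\subset X_{\bk(l)}$ gives $\lambda_{\bk(l)}\le\lambda_\bk$. The limit lies in $X_\bk$, and we conclude by lower semicontinuity.

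For $(iii)$ we use the rearrangement inequality on the circle \cite{BT} (see also \cite[Theorem 1.3]{CM}). It states that, if $h\ge0$ is even and non-increasing on $[0,\pi]$, and $f,g$ are bounded, then
\[
\iint_{\T\times\T}|f(\psi)-g(\psi')|^ph(\psi-\psi')
\]
does not increase when $f$ and $g$ are replaced by their symmetric decreasing rearrangements about a common point. (Adding a constant, one may assume $f,g\ge0$.) We rearrange a minimizer on each $\theta_i$-circle, in the variable $\psi=k_i\theta_i$, about $\psi=\pi/2$. By Lemma \ref{ker}, $R$ does not increase. This operation preserves $Y_\bk$ and commutes with $\iota$. It also preserves order, and therefore monotonicity in the other angles. So we may perform it for one index after the other.
\end{proof}

\noindent
In what follows $u$ is a minimizer as in $(iii)$, and $\lambda=\lambda_\bk$. We let $I\neq\emptyset$ be the set of indices $i$ such that $u$ does depend on $\theta_i$, and we put
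\[
k_I=\min_{i\in I}k_i,\qquad Z=\{x\in\R^N:\ z_i=0\ \text{for all $i\in I$}\}.
\]

\section{Estimates for symmetric eigenfunctions}\label{sec3}

\noindent
We first prove that $u$ vanishes on $Z$ to an order proportional to $k_I$. This comes from an inequality for a single pair of circles.

\begin{lemma}\label{circle}
There is $c_0\in(0,1/4]$, depending only on $N,s,p$, with the following property. Let $h=h_{k,\ell}$ and $a\in\R$, let $f,g\in L^p(\T)$ have mean zero, and let $\xi_1,\xi_2>0$ satisfy $|\log(\xi_1/\xi_2)|\le c_0k\ell$. Then, writing $f=f(\psi)$, $g=g(\psi')$, $h=h(\psi-\psi')$, we have
\[
\iint_{\T\times\T}J(a+f-g)(\xi_1f-\xi_2g)\,h\ge c\min\{\xi_1,\xi_2\}\,E,\qquad E=\iint_{\T\times\T}\omega_a(f-g)\,h.
\]
\end{lemma}

\begin{proof}
Let $\mu=\min\{1,k\ell\}$. We claim that
\begin{equation}\label{poi}
\int_\T\omega_a(\mu f)\le CE.
\end{equation}
For $|\tau|\le2\pi\mu$, we write $f(\psi+\tau)-f(\psi)=\big(f(\psi+\tau)-g(\psi')\big)-\big(f(\psi)-g(\psi')\big)$ and average over $|\psi'-\psi|\le2\pi\mu$. By \eqref{om2} and Lemma \ref{ker}$(i)$, we get $\int\omega_a(f(\cdot+\tau)-f)\le CE$. Let $q=\lceil1/\mu\rceil$. Telescoping and using convexity, for all $\tau\in[0,2\pi]$ we have
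\[
\int_\T\omega_a\Big(\frac{f(\cdot+\tau)-f}q\Big)\le\int_\T\omega_a\big(f(\cdot+\tau/q)-f\big)\le CE.
\]
Averaging in $\tau$, Jensen's inequality gives $\int\omega_a(f/q)\le CE$, and \eqref{poi} follows.

By symmetry and homogeneity we may assume $\xi_1\ge\xi_2=1$. Since $f,g$ have mean zero, \eqref{om1} shows that the left-hand side in the statement is at least $cE+(\xi_1-1)Q$, where
\[
Q=\iint\big(J(a+f-g)-J(a)\big)f\,h.
\]
If $k\ell\le1$, then $|Q|\le CE/\mu$ by \eqref{om2} and \eqref{poi}, while $\xi_1-1\le2c_0\mu$. If $k\ell\ge1$, we note that replacing $h$ with $1$ turns $Q$ into
\[
\iint\big(J(a+f-g)-J(a-g)\big)f\ge0.
\]
So $Q\ge-Ce^{-k\ell/2}E$ by Lemma \ref{ker}$(i)$, \eqref{om2} and \eqref{poi}, while $\xi_1-1\le c_0k\ell\,e^{k\ell/4}$. In both cases $(\xi_1-1)Q\ge-Cc_0E$, and it suffices to take $c_0$ small.
\end{proof}

\noindent
From here on the constants $c,C$ may also depend on $\Omega$, $\bk$ and $u$. On the other hand, we keep track of the dependence of all {\em exponents} on $\bk$.

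\begin{theorem}\label{van}
{\rm (Order of vanishing)} For all $x_0\in Z$ and $r\in(0,1)$ we have
\[
\int_{B_r(x_0)}|u|^p\le Cr^{c_0k_I}.
\]
\end{theorem}

\begin{proof}
Set $M=c_0k_I$, $\varrho(x)=|x-x_0|$ and $\xi=(\varrho+r)^{-M}$. Fix $i\in I$ and let $D_i=u-P_iu$. The weight $\xi$ does not depend on $\theta_i$, and $|\nabla\log\xi|\le M/\rho_i$. Therefore $|\log(\xi(x)/\xi(y))|\le c_0k_i\ell$. We test \eqref{weak} with $\xi D_i$ and apply Lemma \ref{circle} to each pair of $\theta_i$-circles, with $a=\delta P_iu$. This gives
\[
\iint\min\{\xi(x),\xi(y)\}\,\omega_{\delta P_iu}(\delta D_i)\,K\le C\int J(u)\,\xi D_i\le C\int\xi|u|^p.
\]
We keep only the pairs in $\mathcal P=\{2\varrho(x)\le\varrho(y)\le3\varrho(x)\}$, where $K\simeq\varrho(x)^{-N-ps}$ and $\xi(x)\simeq\xi(y)$. Jensen's inequality on the circle of $y$ yields
\begin{equation}\label{van1}
\iint_{\mathcal P}\xi(x)\varrho(x)^{-N-ps}\,\omega_{\delta P_iu}\big(D_i(x)\big)\le C\int\xi|u|^p.
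\end{equation}
Distinguishing whether $|t|\ge\eps|a|$ or not, we see that $\eps^{2-p}|t|^p\le C\omega_a(t)+\eps^2|a|^p$ for all $\eps\in(0,1)$. Let $\mathcal H=\int\xi\varrho^{-ps}|u|^p$, which is finite. Then \eqref{van1} gives
\[
\int\xi\varrho^{-ps}|D_i|^p\le C\eps^p\mathcal H+C\eps^{p-2}\int\xi|u|^p.
\]
Averaging $u$ in all the angles gives zero, because $\iota u=u$. Telescoping, we can then write $u$ as a sum of averages of the functions $D_i$, $i\in I$. Hence $\mathcal H\le C\sum_{i\in I}\int\xi\varrho^{-ps}|D_i|^p$. Choosing $\eps$ small we get
\[
\int\xi\varrho^{-ps}|u|^p\le C\int\xi|u|^p,
\]
with $C$ independent of $r$. The part of the right-hand side where $\varrho^{-ps}\ge2C$ is absorbed on the left, and the remaining part is bounded uniformly in $r$. So $\mathcal H\le C$, which implies the claim.
\end{proof}

\noindent
Next we compare $u$ with its reflections. Fix $i\in I$ and write $k=k_i$. For $|\theta_0|<\pi/(2k)$, let $S_0$ be the reflection $\theta\mapsto2\theta_0-\theta$, and set
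\[
H=\{\sin k(\theta-\theta_0)>0\},\qquad \tilde u=u\circ S_0,\qquad U=u-\tilde u,\qquad \Gamma(x,y)=K_k(x,y)-K_k(x,S_0y).
\]
Since $\sin k\theta-\sin k(2\theta_0-\theta)=2\cos k\theta_0\,\sin k(\theta-\theta_0)$, we have $U\ge0$ in $H$. By rotation invariance, Lemma \ref{ker}$(ii)$ bounds $\Gamma$ from below in $H\times H$. For $x,y\in H$ and $d\in(0,1)$ we also set
\[
G(x,y)=J\big(u(y)-\tilde u(x)\big)-J\big(\tilde u(y)-\tilde u(x)\big)\ge0,\qquad H^d=\big\{x:\ {\rm dist}\big(x,(\Omega\cap H)^c\big)>d\big\}.
\]
Note that $|(\Omega\cap H)\setminus H^d|\le Cd$, and that $\rho\sin k(\theta-\theta_0)\ge d$ in $H^d$.

\begin{lemma}\label{whi}
{\rm (Weak Harnack inequality)} For all $\eps>0$, with $C$ independent of $\eps,d,\theta_0$, we have
\[
\int_{H^d\cap\{U<\eps\}}\int_{\Omega\cap H}G(x,y)\min\{1,\Gamma(x,y)\}\,dy\,dx\le C\eps^{p-1}d^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\zeta=\min\{1,{\rm dist}(\cdot,(\Omega\cap H)^c)/d\}$, so that $[\zeta]^p\le Cd^{-2}$, and let $v=(2\eps\zeta-|U|)_+$. We test \eqref{weak} with $v-v\circ S_0$. The right-hand side is $\lambda\int_H(J(u)-J(\tilde u))v\ge0$. Reflecting the left-hand side onto $H\times H$, and writing $a=\delta\tilde u(x,y)$, we get
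\begin{equation}\label{whi1}
0\le\iint_{H\times H}\big(T_1\,\Gamma(x,y)+T_2\,K_k(x,S_0y)\big),
\end{equation}
where
\[
T_1=\big(J(a+\delta U)-J(a)\big)\delta v,\qquad T_2=T_1+\big(J(a+U(x))-J(a-U(y))\big)\big(v(x)+v(y)\big).
\]
If $\delta v>0$, then $\delta U+\delta v\le2\eps\,\delta\zeta$. So either $\delta U\le0$ and $T_1\le0$, or both $\delta U$ and $\delta v$ lie in $[0,2\eps|\delta\zeta|]$. By symmetry and \eqref{om2}, we have $T_1\le C\eps^p|\delta\zeta|^p$ in all cases. The coefficient of $v(x)$ in $T_2$ is
\[
\big[J(a-U(y)+U(x))-J(a-U(y))\big]+\big[J(a+U(x))-J(a)\big]\le CU(x)^{p-1},
\]
and likewise that of $v(y)$ is at most $CU(y)^{p-1}$. Hence $T_2\le C\eps^p(\zeta(x)^p+\zeta(y)^p)$. Since $\int_HK_k(x,S_0y)\,dy=\int_{H^c}K(x,y)\,dy$, inequality \eqref{whi1} implies
\[
\iint_{H\times H}(T_1)_-\,\Gamma\le C\eps^p[\zeta]^p\le C\eps^pd^{-2}.
\]
Now let $x\in H^d$ and $U(x)<\eps$, so that $v(x)\ge\eps$. Observe that $G=J(a)-J(a-U(y))$. If $U(y)\ge2\eps$, then $v(y)=0$ and $\delta U\le-U(y)/2$, so $(T_1)_-\ge c\eps G$ by \eqref{om1}. If $U(y)<2\eps$, then $G\le C\eps^{p-1}$. The conclusion follows.
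\end{proof}

\noindent
We deduce that the level sets of $u$ are thin. It is essential that, for non-zero levels, the exponent does not depend on $\bk$.

\begin{theorem}\label{lev}
{\rm (Level sets)} Let $\vartheta=(p-1)/(12N^2)$. For all $\eps>0$ and $a\neq0$ we have
\[
\big|\{x\in\Omega:\ |u|<\eps\}\big|\le C\eps^{\vartheta/k_I},\qquad \big|\{x\in\Omega:\ |u-a|<\eps\}\big|\le C\Big(\frac\eps{|a|}\Big)^\vartheta.
\]
\end{theorem}

\begin{proof}
In the first two steps we fix $i\in I$ and use the notation of Lemma \ref{whi}.
\vskip2pt
\noindent
{\em Step 1.} We claim that, for $\tau\in(0,1)$,
\begin{equation}\label{lev1}
\big|\{x\in\Omega:\ |u-u\circ S_i|<\tau\}\big|\le C\tau^{\frac{p-1}{k_i+3}}.
\end{equation}
Take $\theta_0=0$. Then $U\not\equiv0$, because $u$ is monotone and non-constant in $\sin k\theta$. As $u$ is bounded, $G(x,y)\ge cU(y)$. By Lemma \ref{ker}$(ii)$, the inner integral in Lemma \ref{whi} is at least $cd^k$ for $x\in H^d$. So the measure in \eqref{lev1} is at most $Cd+C\tau^{p-1}d^{-k-2}$, and we choose $d=\tau^{(p-1)/(k+3)}$.
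\vskip2pt
\noindent
{\em Step 2.} We claim that, for all $a\in\R$ and $\eps,\tau>0$,
\begin{equation}\label{lev2}
\big|\{x\in\Omega:\ |u-a|<\eps,\ |u-u\circ S_i|\ge\tau\}\big|\le C\Big(\frac\eps\tau\Big)^{\frac{p-1}{12N}}.
\end{equation}
Let $E$ be this set. We may assume $\tau\ge8\eps$ and $e=|E|>0$. Let $d_1=ce$ with $c$ small. Removing from $E$ the points where $\rho<d_1$ or $|\sin k\theta|<d_1$, we lose at most half of its measure. We cover the remaining values of $\hat x$ by $Cd_1^{1-N}$ cubes of side $d_1$ contained in $\{\rho\ge d_1\}$. For one of these cubes, the set $V$ of all $x\in\Omega$ with $\hat x$ in the cube meets what is left of $E$ in a set $E'$ with
\[
e':=|E'|\ge ce^N.
\]
The set $V$ is rotation invariant, and $E'$ is $2\pi/k$-periodic. On $V$ we have $\rho\simeq\rho'\ge c|\hat x-\hat y|$, so Lemma \ref{ker}$(ii)$ gives, for any $\theta_0$,
\begin{equation}\label{lev3}
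\min\{1,\Gamma(x,y)\}\ge c\sin k(\theta-\theta_0)\sin k(\theta'-\theta_0)\qquad\text{for $x,y\in V\cap H$.}
\end{equation}
The mean of $|E'\cap S_0E'|$ over $|\theta_0|<\pi/(2k)$ equals $\int(P\chi_{E'})^2\ge e'^2/|\Omega|$. So we can pick $\theta_0$ with
\[
\cos k\theta_0\ge ce'^2,\qquad |E'\cap S_0E'|\ge ce'^2.
\]
If $d$ is a small multiple of $e'^2$, the set $E''=E'\cap S_0E'\cap H^d$ still has measure at least $ce'^2$. On $E''$ we have $U<2\eps$, $|\tilde u-a|<\eps$ and $\sin k(\theta-\theta_0)\ge ce'^2$.

Fix $x\in E''$ and set $f(y)=J(u(y)-\tilde u(x))$. On each circle $f$ is a non-decreasing function of $\sin k\theta'$, and in particular it is orthogonal to $\cos k\theta'$. Hence
\[
\int_{V\cap H}G(x,y)\sin k(\theta'-\theta_0)\,dy=\int_Vf\sin k(\theta'-\theta_0)\,dy=\frac{\cos k\theta_0}2\int_V|f-f\circ S_i|\,|\sin k\theta'|\,dy.
\]
For $y\in E'$ we have $|u(y)-\tilde u(x)|\le\tau/4$ and $|u(S_iy)-\tilde u(x)|\ge3\tau/4$, so $|f-f\circ S_i|\ge c\tau^{p-1}$. The last expression is thus at least $c\,e\,e'^3\tau^{p-1}$. By \eqref{lev3} and Lemma \ref{whi}, we get
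\[
e\,e'^7\tau^{p-1}\le C\eps^{p-1}e'^{-4}.
\]
Therefore $e^{12N}\le C(\eps/\tau)^{p-1}$, which is \eqref{lev2}.
\vskip2pt
\noindent
{\em Step 3.} For the first estimate we may assume $\eps<1$. We choose $i\in I$ with $k_i=k_I$, and add \eqref{lev1} and \eqref{lev2} with $a=0$, $\tau=\sqrt\eps$.

For the second one, let $\Lambda=(|a|/\eps)^{1/(m+1)}$, which we may assume to be at least $2$, and let $\eps_j=\Lambda^j\eps$. Given $x$ with $|u(x)-a|<\eps$, set $x_0=x$ and $x_j=S_jx_{j-1}$. Since $u(x_m)=-u(x)$, there is a first $j\in\{1,\dots,m\}$ such that $|u(x_j)-a|\ge\eps_j$. Then $j\in I$, and $x_{j-1}$ belongs to the set
\[
\big\{|u-a|<\eps_{j-1},\ |u-u\circ S_j|\ge\eps_j/2\big\}.
\]
By \eqref{lev2}, its intersection with $\Omega$ has measure at most $C\Lambda^{-(p-1)/(12N)}$. Reflections preserve measure and $m+1\le N$, so we conclude by summing over $j$.
\end{proof}

\section{Instability and conclusion}\label{sec4}

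\noindent
We fix a ball $B_*\Subset\Omega$ centered at the origin. By Lemma \ref{sym}$(i)$, if all the entries of $\bk$ are large, then
\begin{equation}\label{large}
\lambda\ge1+\sup_{B_*}\kappa.
\end{equation}
For $w\in\W$ we set
\[
\mathcal D(w)=\iint_{\Omega\times\Omega}\omega_{\delta u}(\delta w)K,\qquad \mathcal N(w)=\int_\Omega\omega_u(w).
\]
The functional $v\mapsto[v]^p-\lambda\|v\|_p^p$ vanishes at $u$ together with its derivative. So, by \eqref{split}, \eqref{om1} and \eqref{large}, for all $w$ supported in $B_*$ we have
\begin{equation}\label{exp}
[u+w]^p-\lambda\|u+w\|_p^p\le C\mathcal D(w)-c\,\mathcal N(w).
\end{equation}
The next result says that the negative term prevails for suitable bumps centered on $Z$.

\begin{theorem}\label{ins}
{\rm (Instability)} There is $k_*=k_*(N,s,p,\Omega)$ such that, if $\min_ik_i\ge k_*$, then \eqref{large} holds together with the following property. Let $V\subset B_*$ be open, let $\Sigma\subset V\cap Z$ be a non-degenerate segment, and let $L\in\N$, $\eps>0$. Then there are non-zero Lipschitz functions $w_1,\dots,w_L$ with disjoint supports in $V$, each one radial about a point of $\Sigma$, such that
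\[
\max_\nu\mathcal D(w_\nu)\le\eps\min_\nu\mathcal N(w_\nu).
\]
\end{theorem}

\begin{proof}
We first fix the parameters. Set
\[
\beta=\frac{p(1-s)}N,\qquad \vartheta_1=\min\Big\{2-p,\frac{\vartheta\beta}2\Big\},\qquad \gamma=\frac{5N}{c_0k_I},
\]
and let $n>5N/(c_0\vartheta_1)$ be an integer, depending only on $N,s,p$. We take $k_*$ so large that \eqref{large} holds and $5N/(c_0k_*)<\vartheta_1/(4n)$. Since $k_I\ge k_*$, we have
\begin{equation}\label{par}
\gamma<\frac{\vartheta_1}{4n}<1,\qquad \frac\gamma n<\frac{\vartheta_1}{k_I}.
\end{equation}
We choose $Ln^2$ disjoint balls $B_{2r}(x_\nu)\Subset V$, centered on $\Sigma$ and of measure less than $1$. In this proof, constants may depend on $r$, but not on the small number $t_0>0$. For $0\le j\le n$ we set
\[
\Lambda=t_0^{-1/(4n)},\qquad t_j=\Lambda^{2j}t_0\le t_0^{1/2},\qquad r_j=\Big(1+\frac jn\Big)r,\qquad \mu_{\nu,j}=\big|\{|u|<t_j\}\cap B_{r_j}(x_\nu)\big|.
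\]
{\em Choice of the level.} The ball centered at $x_\nu$ with radius $t_0^{4/(c_0k_I)}$ has measure $c\,t_0^{4\gamma/5}$. By Theorem \ref{van} and Chebyshev's inequality, the part of it where $|u|\ge t_0$ has measure at most $Ct_0^{4-p}\le Ct_0^2$. Hence, for small $t_0$,
\[
t_0^\gamma\le\mu_{\nu,0}\le\mu_{\nu,1}\le\dots\le\mu_{\nu,n}\le1.
\]
Divide $[t_0^\gamma,1]$ into $n$ intervals whose endpoints have ratio $t_0^{-\gamma/n}$. For each $\nu$, two consecutive terms $\mu_{\nu,j},\mu_{\nu,j+1}$ lie in the same interval. There are $n^2$ possible choices of $j$ and of the interval, so at least $L$ of the balls share both. After relabeling, there are $j<n$ and $\mu\ge t_0^\gamma$ such that
\[
\mu\le\mu_{\nu,j}\le\mu_{\nu,j+1}\le t_0^{-\gamma/n}\mu\qquad\text{for $\nu=1,\dots,L$.}
\]
We put $t=t_j$ and $w_\nu=t\eta_\nu$. Here $\eta_\nu$ is radial about $x_\nu$, takes values in $[0,1]$, equals $1$ in $B_{r_j}(x_\nu)$, vanishes outside $B_{r_{j+1}}(x_\nu)$, and has Lipschitz constant $n/r$. By \eqref{om1},
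\begin{equation}\label{gain}
\mathcal N(w_\nu)\ge c\,t^p\mu.
\end{equation}
{\em Estimate of the energy.} Again by \eqref{om1}, we have $\omega_a(tb)\le Ct^p|b|^p\min\{1,t/|a|\}^{2-p}$ for $|b|\le1$. Therefore
\[
\mathcal D(w_\nu)\le Ct^p\int_{B_{r_{j+1}}(x_\nu)}\int_\Omega\min\Big\{1,\frac t{|\delta u|}\Big\}^{2-p}|x-y|^{N\beta-N}\,dy\,dx.
\]
Recall that $\int_E|x-y|^{N\beta-N}dy\le C|E|^\beta$ for all measurable $E$. We split the double integral into three parts.
\begin{itemize}[leftmargin=0.7cm]
\item The pairs with $|\delta u|\ge\Lambda t$ contribute at most $C\Lambda^{p-2}$.
\item Let $|\delta u|<\Lambda t$ and $|u(x)|\ge t_{j+1}=\Lambda^2t$. By Theorem \ref{lev} with $a=u(x)$, the point $y$ ranges in a set of measure at most $C\Lambda^{-\vartheta}$. The contribution is at most $C\Lambda^{-\vartheta\beta}$.
\item Let $|\delta u|<\Lambda t$ and $|u(x)|<t_{j+1}$. Then $x$ ranges in a set of measure $\mu_{\nu,j+1}$, and $|u(y)|<2t_0^{1/2}$. By Theorem \ref{lev}, the contribution is at most $C\mu_{\nu,j+1}t_0^{\vartheta\beta/(2k_I)}$.
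\end{itemize}
Adding up and using $\mu\ge t_0^\gamma$, we obtain
\[
\mathcal D(w_\nu)\le Ct^p\mu\Big(t_0^{\frac{\vartheta_1}{4n}-\gamma}+t_0^{\frac{\vartheta_1}{k_I}-\frac\gamma n}\Big).
\]
Both exponents are positive by \eqref{par}. In view of \eqref{gain}, it suffices to take $t_0$ small.
\end{proof}

\begin{remark}
The assumption $p<2$ is decisive here, since the factor $\min\{1,t/|\delta u|\}^{2-p}$ is what makes $\mathcal D$ small. The assumption $2m<N$ ensures that $Z$ contains a segment. For a planar disc, $Z$ reduces to a point.
\end{remark}

\noindent
We use Theorem \ref{ins} twice. First we place the bumps along the $x_N$-axis.

\begin{lemma}\label{acc}
If $\min_ik_i\ge k_*$, then $\lambda_\bk$ is the limit of a sequence of strictly smaller eigenvalues.
\end{lemma}

\begin{proof}
On $Y_\bk$ we consider the $\iota$-invariant functional
\[
\Phi(v)=\tfrac12[v]^{2p}-\|v\|_p^p.
\]
It is $C^1$ and coercive. By uniform convexity and the compact embedding in $L^p(\Omega)$, it satisfies the Palais-Smale condition. A critical point at a level $b<0$ is an eigenfunction with eigenvalue $(-2b)^{-1/2}$. Moreover,
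\begin{equation}\label{ray}
\min_{\tau>0}\Phi(\tau v)=-\frac1{2R(v)^2}\qquad\text{for $v\neq0$,}
\end{equation}
and the optimal $\tau$ is a continuous, $\iota$-invariant function of $v$. So the minimum of $\Phi$ on $X_\bk$ is $b_*=-1/(2\lambda^2)$, and $\iota$ has no fixed point in $\mathcal U=\{\Phi<b_*\}$. The genus of an invariant set $A\subset\mathcal U$ is the least $q$ for which there is a continuous $f:A\to\R^q\setminus\{0\}$ with $f\circ\iota=-f$.

Given $L$, we apply Theorem \ref{ins} with $V=B_*$ and $\Sigma$ on the $x_N$-axis. The functions $w_\nu$ do not depend on the angles, so $w_\nu\in Y_\bk$ and $\iota w_\nu=-w_\nu$. For $a\in\partial[-1,1]^L$ set $w_a=\sum_\nu a_\nu w_\nu$. By \eqref{om2} and the disjointness of the supports,
\[
\mathcal D(w_a)\le C_L\max_\nu\mathcal D(w_\nu),\qquad \mathcal N(w_a)\ge\min_\nu\mathcal N(w_\nu).
\]
If $\eps$ is small, \eqref{exp} gives $R(u+w_a)<\lambda$ for all such $a$. Also, $\iota(u+w_a)=u+w_{-a}$. Rescaling as in \eqref{ray} and using the Borsuk-Ulam theorem, we obtain a compact invariant subset of $\mathcal U$ of genus at least $L$. Hence the non-decreasing sequence
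\[
b_L=\inf\Big\{\max_A\Phi:\ A\subset\mathcal U\ \text{compact, invariant, of genus at least $L$}\Big\}
\]
satisfies $-\infty<b_L<b_*$. By the equivariant deformation lemma \cite[Section II.3]{St}, each $b_L$ is a critical value.

Assume that $b=\lim b_L<b_*$. The critical set at level $b$ is a compact subset of $\mathcal U$, so it has an invariant open neighborhood $\mathcal O$ whose closure lies in $\mathcal U$ and has finite genus $q$. The deformation lemma gives $\tau>0$ and an equivariant continuous map from $\{\Phi\le b+\tau\}\setminus\mathcal O$ into $\{\Phi\le b-\tau\}$. We apply it to $A\setminus\mathcal O$, where $A$ has genus at least $L+q$ and $\max_A\Phi\le b+\tau$. As $A\setminus\mathcal O$ has genus at least $L$, we get $b_L\le b-\tau$ for every $L$, a contradiction. Thus the eigenvalues $(-2b_L)^{-1/2}<\lambda$ converge to $\lambda$.
\end{proof}

\noindent
Then we place the bumps, with alternating signs, along a circle.

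\begin{lemma}\label{str}
Let $\min_ik_i\ge k_*$ and $k_j=\infty$, and let $\bk(l)$ be as in Lemma \ref{sym}$(ii)$. Then $\lambda_{\bk(l)}<\lambda_\bk$ for all $l\in\N$.
\end{lemma}

\begin{proof}
Since $j\notin I$, the ray on which $\theta_j=\pi/(2l)$ and all the coordinates other than $z_j$ vanish is contained in $Z$. We apply Theorem \ref{ins} with $L=1$, with $V=B_*\cap\{z_j\ne0,\ 0<\theta_j<\pi/l\}$, and with $\Sigma$ on this ray. The function $w_1$ does not depend on $\theta_i$ for $i\neq j$, and is even about $\theta_j=\pi/(2l)$. Let $O$ be the rotation of $z_j$ by the angle $\pi/l$, and set
\[
w=\sum_{q=0}^{2l-1}(-1)^q\,w_1\circ O^q.
\]
Then $w\in X_{\bk(l)}$, and so $u+w\in X_{\bk(l)}$. As $u\circ O=u$, we have $\mathcal D(w)\le C_l\mathcal D(w_1)$ and $\mathcal N(w)=2l\,\mathcal N(w_1)$. If $\eps$ is small, \eqref{exp} gives $R(u+w)<\lambda_\bk$.
\end{proof}

\noindent
The main result now follows by induction.

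\begin{proof}[Proof of Theorem \ref{main}]
We claim that, if $\min_ik_i\ge k_*$ and exactly $q\le m-1$ entries of $\bk$ are infinite, then
\[
\lambda_\bk\in\sigma^{(q+1)}(\Omega).
\]
For $q=0$ this is Lemma \ref{acc}. Let $q\ge1$, and replace one infinite entry of $\bk$ with an integer $l\ge k_*$. By the inductive hypothesis, $\lambda_{\bk(l)}\in\sigma^{(q)}(\Omega)$. By Lemma \ref{str} and Lemma \ref{sym}$(ii)$, these numbers are strictly smaller than $\lambda_\bk$ and converge to it as $l\to\infty$. This proves the claim.

In particular, $\lambda_{(k,\infty,\dots,\infty)}\in\sigma^{(m)}(\Omega)$ for every $k\ge k_*$. By Lemma \ref{sym}$(i)$ these numbers tend to infinity, so $\sigma^{(m)}(\Omega)$ is unbounded. Finally, a ball centered at the origin satisfies the assumptions with $m=\lfloor(N-1)/2\rfloor$.
\end{proof}

\end{document}
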